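\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\Rc}{\mathring{R}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SO}{SO}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Periodic Schwarzschild metrics and negative Einstein metrics\\
on simply connected four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

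\begin{abstract}
We construct Einstein metrics of negative scalar curvature on the
connected sum of $n$ copies of $S^2\times S^2$, for infinitely many $n$.
The metrics have holonomy $\SO(4)$, and they are linearly unstable.
They are obtained by closing the cusps of hyperbolic manifolds with
periodic chains of Schwarzschild metrics.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Negative Einstein metrics}

Let $(M,g)$ be a closed Riemannian manifold. We call $g$ a negative
Einstein metric if $\Ric(g)$ is a negative constant multiple of $g$.
On symmetric $2$-tensors, we have the operator
\begin{equation}
\label{eq;L}
 Lh=\nabla^{\ast}\nabla h-2\Rc h,
 \qquad (\Rc h)_{ij}=\sum R_{ikjl}h_{kl},
\end{equation}
where the sign is such that $\Rc g=\Ric(g)$. An Einstein metric is
called unstable if $L$ has a negative eigenvalue on the trace-free and
divergence-free tensors.

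We are concerned with the following questions. See
\cite{Besse,Anderson-survey} for the background of the first two, and
\cite{DWW} for the third.
\begin{description}
\item[(Q1)] Is there a negative Einstein metric on a closed simply
connected manifold which is not K\"ahler?
\item[(Q2)] Can a closed smooth $4$-manifold carry both a negative
Einstein metric and a metric of positive scalar curvature?
\item[(Q3)] Can a negative Einstein metric on a closed manifold be
unstable?
\end{description}
As far as we know, all three have been open. We shall answer them
affirmatively by a single construction.

\subsection{Previous works}

\subsubsection{Constructions of negative Einstein metrics}

The classical examples are locally symmetric spaces and the
K\"ahler-Einstein metrics of Aubin and Yau (see \cite{Besse}). Anderson
\cite{Anderson-Dehn} and Bamler \cite{Bamler} obtained Einstein metrics
on Dehn fillings of hyperbolic manifolds along long curves. Fine and
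Premoselli \cite{FP}, and then Hamenst\"adt and J\"ackel \cite{HJ},
obtained them on branched coverings of hyperbolic manifolds. These
fillings and coverings have infinite fundamental group. A Dehn filling
of a hyperbolic $4$-manifold along short curves can be simply connected,
by an example of Ivan\v{s}i\'c \cite{Ivansic}, but the gluing of
\cite{Anderson-Dehn,Bamler} does not apply to it.

Catanese and LeBrun \cite{CL} found manifolds of dimension $8,12,\ldots$
with Einstein metrics of both signs. In dimension $4$, their method
gives pairs of manifolds which are homeomorphic but not diffeomorphic.
A K\"ahler metric cannot answer (Q2), because of the Seiberg-Witten
invariants. It cannot answer (Q3) either, by \cite{DWW}.

\subsubsection{Schwarzschild metrics}

The Riemannian Schwarzschild metric is a complete Ricci-flat metric on
$\R^2\times S^2$, asymptotic to $S^1\times\R^3$. Its negative mode was
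found by Gross, Perry and Yaffe \cite{GPY}. Anderson
\cite{Anderson-Hausdorff} used it to perform surgery on short circles
while keeping the Ricci curvature small. Periodic chains of
Schwarzschild black holes are due to Myers \cite{Myers} and Korotkin and
Nicolai \cite{KN}. Their Riemannian form was studied by Khuri, Reiris,
Weinstein and Yamada \cite{KRWY}.

There are related gluing constructions for other signs of the Einstein
constant. Gross and Wilson \cite{GW} used a periodic Gibbons-Hawking
metric for $K3$ surfaces, and Foscolo \cite{Foscolo} glued ALF spaces
into a collapsed circle fibration. See also the recent work of Li and
Sun \cite{LS} on compact toric Einstein $4$-manifolds.

\subsection{Main theorem}

\begin{thm}
\label{thm;main}
Let $p$ be a sufficiently large even integer, and set
$n=4p^{24}+24p^{15}-1$. Then, the connected sum $\#n(S^2\times S^2)$,
with its standard smooth structure, has a Riemannian metric $g$ with the
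following properties.
\begin{itemize}
\item $\Ric(g)=-3g$.
\item The holonomy group of $g$ is $\SO(4)$.
\item $L$ has at least $24p^{15}$ negative eigenvalues, counted with
multiplicity, on the trace-free and divergence-free tensors.
\end{itemize}
\end{thm}

Sha and Yang \cite{SY} proved that $\#n(S^2\times S^2)$ has a metric of
positive Ricci curvature for every $n$. Hence, we obtain the following.

\begin{cor}
Infinitely many closed simply connected smooth $4$-manifolds carry both
a negative Einstein metric and a metric of positive Ricci curvature.
In particular, a negative Einstein metric in dimension $4$ need not
attain the Yamabe invariant of the manifold.
\hfill\qed
\end{cor}

\begin{rem}
The exponents in Theorem {\rm\ref{thm;main}} are chosen for convenience.
The method gives nothing for small $n$. In particular, it does not
apply to $S^4$.
\hfill\qed
\end{rem}

\subsection{Periodic solutions and dimensional reduction}

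Our construction has a parallel in Mochizuki's study of periodic monopoles
\cite{Mochizuki}. He treats a solution on $S^1\times\C$ as an object of
infinite rank over $\C$. Up to twists of rank one with logarithmic
growth, it is exponentially close at infinity to its $S^1$-invariant
part. The invariant part is governed by the dimensionally reduced
equation, and the total growth rate is fixed by the singularities in one
period.

A similar picture appears for the Einstein equation. (No theorem of
\cite{Mochizuki} is needed for it.) A periodic chain of Schwarzschild
metrics is encoded by a harmonic function on $S^1\times\C$ with
logarithmic growth. It is exponentially close to an invariant metric,
which solves an ordinary differential equation. In the reduced equation,
the Einstein constant can be changed from $0$ to $-3$ explicitly, and
the new solution is asymptotic to a hyperbolic cusp. We thus obtain a
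very accurate approximate solution which closes a cusp
(\S\ref{section;examples}, \S\ref{section;approximate}). An ordinary
Dehn filling kills one long curve. This filling kills a long curve and
also a short one.

In \S\ref{section;manifolds}, we construct hyperbolic manifolds whose
fillings of this kind are connected sums of copies of $S^2\times S^2$.
In \S\ref{section;linear}, we invert $L$ uniformly in $p$. Reflections
remove the kernel which comes from translating the Schwarzschild pieces.
Away from those pieces, we use the integral formula of Koiso
\cite{Koiso}. In \S\ref{section;proof}, we solve the nonlinear equation
by combining $L^2$-estimates with H\"older estimates, as in \cite{FP}.

\subsection{Convention}

Positive constants denoted by $C$ and $c$ are independent of the large
parameters $\Lambda$ and $p$, and may change from line to line. In
estimates of derivatives, they may depend on the order. We write
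$A\asymp B$ if $cB\leq A\leq CB$.

\section{Basic examples of Einstein metrics}
\label{section;examples}

We recall the Schwarzschild metric and its periodic version, and we
prove estimates which are uniform in the period. Then, we describe the
invariant solutions of $\Ric=-3g$.

\subsection{The Schwarzschild metric}

Let $(\rho,\varphi,z)$ be the cylindrical coordinate system of $\R^3$.
Let $U(\rho,z)$ be harmonic on $\{\rho>0\}$, and let $\nu$ satisfy
\begin{equation}
\label{eq;nu}
 d\nu=\rho(U_{\rho}^2-U_z^2)\,d\rho+2\rho U_{\rho}U_z\,dz.
\end{equation}
Then, as is classical, the following Weyl metric is Ricci-flat:
\begin{equation}
\label{eq;Weyl}
 e^{2U}d\tau^2+e^{-2U}\bigl(e^{2\nu}(d\rho^2+dz^2)+\rho^2d\varphi^2\bigr).
\end{equation}
We take $\tau\in\R/4\pi\Z$ and $\varphi\in\R/2\pi\Z$. We set
\[
 U_0=-\frac12\int_{-1/2}^{1/2}\frac{d\zeta}{\sqrt{\rho^2+(z-\zeta)^2}},
\]
and let $\nu_0$ be the corresponding solution of (\ref{eq;nu}) which
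vanishes at infinity. Under the substitution
$\rho=\sqrt{r(r-1)}\sin\theta$, $z=(r-\frac12)\cos\theta$, the metric
(\ref{eq;Weyl}) for $(U_0,\nu_0)$ becomes the Schwarzschild metric
\[
 \gamma_0=f\,d\tau^2+f^{-1}dr^2+r^2(d\theta^2+\sin^2\theta\,d\varphi^2),
 \qquad f=1-r^{-1}.
\]
It is smooth on $\R^2\times S^2$, and $r$ is a smooth function there.
The sphere $\{r=1\}$ is called the bolt.

\subsection{Periodic Schwarzschild metrics}
\label{subsection;periodic}

\subsubsection{Statement}

Let $\Lambda$ be a large real number, and set $a=\Lambda^{-1}$. We put
\[
 U=U_0+W,\qquad
 W=\sum_{m\neq0}\Bigl(U_0(\rho,z-m\Lambda)-U_0(0,\tfrac12-m\Lambda)\Bigr).
\]
The function $U$ is invariant under $z\mapsto-z$ and
$z\mapsto\Lambda-z$. These reflections have fixed points in
$\{\rho>0\}$, so any solution $\nu$ of (\ref{eq;nu}) is also invariant.
On the axis, $\nu$ is locally constant outside the segments
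$|z-m\Lambda|\leq\frac12$. By the invariance, we may normalize it to
vanish on all of that part of the axis. Let $\gamma_{\Lambda}$ denote
the resulting metric (\ref{eq;Weyl}).

We complete the domain at $\rho=0$ by collapsing the $\tau$-circles over
the segments $|z-m\Lambda|\leq\frac12$, and the $\varphi$-circles over
the closure of the rest of the axis. We obtain a smooth manifold $\calZ$
with one bolt for each $m\in\Z$. Around each bolt, we use the
coordinates $(r,\theta)$ translated in $z$.

We set $(x_1,x_2,x_3)=(\tau,\varphi,z)$, $D=1-a+a^2$, and
\[
 (q_1,q_2,q_3)=D^{-1}(a,\,1-a,\,a^2-a)=(0,1,0)+O(a).
\]
Note that $\sum q_i=\sum q_i^2=1$.

\begin{prop}
\label{prop;periodic}
The metric $\gamma_{\Lambda}$ is smooth and Ricci-flat on $\calZ$, and
the following holds.
\begin{itemize}
\item[\rm(i)] On $\{r\leq3\Lambda/4\}$, we have
$|\nabla^l(\gamma_{\Lambda}-\gamma_0)|\leq Ca\,r^{-l}$.
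\item[\rm(ii)] There exist numbers $B_0,\ldots,B_3$, continuous in
$\Lambda$ and tending to $1$ as $\Lambda\to\infty$, with the following
property. Set
\[
 \hat s=B_0\Lambda(\rho/\Lambda)^D,\qquad
 \gamma^{\sharp}=d\hat s^2+\sum_{i=1}^3B_i^2\hat s^{2q_i}dx_i^2.
\]
Then, $|\nabla^l(\gamma_{\Lambda}-\gamma^{\sharp})|
\leq Ca\,\rho^{-l}e^{-\rho/\Lambda}$ on $\{\rho\geq\Lambda/2\}$.
\end{itemize}
\end{prop}

The norms are those of $\gamma_0$ in (i), and of $\gamma^{\sharp}$ in
(ii). The regions in (i), taken for all the bolts, and the region in
(ii) cover $\calZ$.

\subsubsection{Proof of Proposition \ref{prop;periodic}}

Near a bolt, $\gamma_{\Lambda}$ is a distorted black hole in the sense
of \cite{GH}. On the ball of radius $0.9\Lambda$ in $\R^3$, the function
$W$ is harmonic and $O(a)$. Hence, as a function of $\sigma=\rho^2$ and
$z$, it satisfies
\begin{equation}
\label{eq;W}
 |\del_{\sigma}^i\del_z^lW|\leq C\Lambda^{-1-2i-l}
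\end{equation}
on the ball of radius $0.8\Lambda$. We set $V=\nu-\nu_0$ and
$y=\cos\theta$. The part of (\ref{eq;nu}) which is bilinear in $U_0$ and
$W$ equals $2(1-y^2)W_{\sigma}\,dr+W_z\,dy$. Therefore,
\[
 V=-\int_y^1W_z\,dy
 +\int_0^{\sigma}\bigl(2\sigma W_{\sigma}^2-\tfrac12W_z^2\bigr)\,d\sigma,
\]
where $r$ is fixed in the first integral, and $z$ in the second. Thus,
$V$ is a smooth function of $(r,y)$. By (\ref{eq;W}), the functions $W$
and $V$ are $O(a)$ together with their derivatives by $r\del_r$ and
$\del_y$. Because $W_z$ is odd in $z$, we have $V=0$ at $y=\pm1$.
Because $W(0,\frac12)=0$, we have $V=2W$ at $r=1$. Now,
\begin{multline*}
 \gamma_{\Lambda}=e^{2W}\Bigl(f\,d\tau^2+f^{-1}dr^2
 +\frac{e^{2V-4W}-1}{f}\,dr^2\Bigr)\\
 +e^{-2W}r^2\Bigl(d\theta^2+\sin^2\theta\,d\varphi^2
 +\frac{e^{2V}-1}{1-y^2}\,dy^2\Bigr).
\end{multline*}
The two quotients are smooth in $(r,y)$, and they obey the same bounds
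as $V$. We obtain the smoothness and (i).

On $\{\rho>0\}$, the Fourier expansion of $U$ in $z$ is
\[
 U=a\log(\rho/\Lambda)+c_0
 +\sum_{m\geq1}b_mK_0(2\pi m\rho/\Lambda)\cos(2\pi mz/\Lambda),
 \qquad|b_m|\leq2a,
\]
where $K_0$ is the modified Bessel function. For $\rho\geq\Lambda/2$,
the sum is $O(ae^{-6\rho/\Lambda})$, together with its derivatives by
$\Lambda\del_{\rho}$ and $\Lambda\del_z$. By (\ref{eq;nu}), we obtain
$\nu=a^2\log(\rho/\Lambda)+c_1+O(ae^{-5\rho/\Lambda})$ in the same
sense. At $\rho=\Lambda/2$, both $U$ and $\nu$ are $O(a)$ by the first
part. Hence, $c_0$ and $c_1$ are $O(a)$.

Let $\gamma^{\sharp}$ be the metric (\ref{eq;Weyl}) for
$U^{\sharp}=a\log(\rho/\Lambda)+c_0$ and
$\nu^{\sharp}=a^2\log(\rho/\Lambda)+c_1$, and set
$\hat s=\int_0^{\rho}e^{\nu^{\sharp}-U^{\sharp}}d\rho$. We obtain the
form in (ii) with $B_i=1+O(a\log\Lambda)$.
\hfill\qed

\subsection{Invariant Einstein metrics}

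For $s>0$, we set
\[
 F_i(s)=\Bigl(\frac{\sinh3s}{3}\Bigr)^{1/3}
 \Bigl(\frac23\tanh\frac{3s}{2}\Bigr)^{q_i-1/3}.
\]
The following expansions hold uniformly in $\Lambda$, and they may be
differentiated:
\begin{equation}
\label{eq;F}
 F_i=s^{q_i}\bigl(1+O(s^2)\bigr)\quad(s\leq1),\qquad
 F_i=4^{-1/3}(2/3)^{q_i}e^s\bigl(1+O(e^{-3s})\bigr)\quad(s\geq1).
\end{equation}

\begin{lem}
\label{lem;neck}
For any positive numbers $A_i$, the metric
$g^{\sharp}=ds^2+\sum A_i^2F_i^2dx_i^2$ satisfies
$\Ric(g^{\sharp})=-3g^{\sharp}$. If $\varrho=\min\{s,1\}$, its sectional
curvatures lie between $-C-Ca\varrho^{-2}$ and
$-c\varrho^2+Ca\varrho^{-2}$.
\end{lem}
\pf
We set $\kappa_i=F_i'/F_i=(\cosh3s+3q_i-1)/\sinh3s$. From
$\sum q_i=\sum q_i^2=1$, we obtain $\kappa_i'+\kappa_i\sum_j\kappa_j=3$
and $\sum_{i<j}\kappa_i\kappa_j=3$. These are the Einstein equations.
The curvature operator is diagonal for the coordinate planes, and its
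eigenvalues are $-\kappa_i\kappa_j$ $(i<j)$, each taken twice. For
$(q_i)=(0,1,0)$, they take the values $-\tanh^2(3s/2)$ and
$-(\cosh3s+2)/(\cosh3s+1)$. A change of the $q_i$ by $O(a)$ changes them
by $O(a\varrho^{-2})$.
\hfill\qed

\section{The underlying manifolds}
\label{section;manifolds}

Let $p$ be a large even integer, and set $k=p^8$. We construct a
hyperbolic manifold $N$ by reflecting the ideal $24$-cell. (See
\cite{KM} for such constructions.) We close its cusps with quotients of
$\calZ$, and we determine the diffeomorphism type of the result.

\subsection{The ideal $24$-cell}

Let $e_1,e_2,e_3$ be the imaginary units of the quaternions. Let $\calT$
be the binary tetrahedral group, which consists of $\pm1$, $\pm e_i$ and
$(\pm1\pm e_1\pm e_2\pm e_3)/2$. In the Klein model of hyperbolic
$4$-space, the inequalities $\langle\,\cdot\,,x\rangle\leq1/\sqrt2$
$(x\in\calT)$ define the regular ideal $24$-cell $\Pi$. Let $\Pi_x$ be
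the facet corresponding to $x$. We recall its structure.
\begin{itemize}
\item Distinct facets $\Pi_x$ and $\Pi_y$ meet if and only if
$\langle x,y\rangle=\frac12$. In that case, they meet orthogonally in an
ideal triangle.
\item The $24$ vertices are ideal. They form the nontrivial coset of
$\calT$ in the binary octahedral group.
\item The link of a vertex $v$ is a Euclidean cube. Its opposite faces
correspond to $v(1\pm e_i)/\sqrt2$ $(i=1,2,3)$. The $i$-th pair has the
form $\{x,xe_i\}$. We call it the pair of type $i$ at $v$.
\end{itemize}

We define $\pi:\calT\to\{\pm e_1,\pm e_2,\pm e_3\}$ by
$\pi(x)=xe_1x^{-1}$. Its fibres are the cosets $\{\pm x,\pm xe_1\}$, and
$\pi(xe_2)=\pi(xe_3)=-\pi(x)$. Moreover, $\pi(x)$ is orthogonal to
$\pi(y)$ if and only if $\langle x,y\rangle=\pm\frac12$. We label the
six faces of the cube $[0,1]^3$ by their outer normals $\pm e_i$.

\subsection{Hyperbolic manifolds and their fillings}
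\label{subsection;fillings}

We set $T=(\R/2k\Z)^3$. Let $G$ be the group of isometries of $T$
generated by the reflections in the faces of $[0,1]^3$. It is a product
of three dihedral groups, and $|G|=8k^3$. Let $R_x\in G$ be the
reflection in the face $\pi(x)$. Let $N$ be the quotient of
$G\times\Pi$ by the relations $(b,w)\sim(bR_x,w)$ for $w\in\Pi_x$.
Facets which meet are sent to perpendicular faces of the cube. Hence,
$N$ is a complete hyperbolic manifold of finite volume, on which $G$
acts effectively.

At a vertex of $\Pi$, the three pairs are sent by $\pi$ to three
different axes. The pair of type $1$ is sent to a single face, and each
of the other pairs is sent to two opposite faces. Hence, the stabilizer
of a cusp of $N$ has order $8k^2$, and $N$ has $24k$ cusps. The cross
section of each cusp is
\[
 \{(t_1,t_2,t_3)\}=(\R/2\Z)\times(\R/2k\Z)\times(\R/2k\Z),
\]
with a multiple of the metric $\sum dt_i^2$. Here, the facets of type
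$i$ are at the integer values of $t_i$. We identify $t_2$ and $t_3$ with
the corresponding two coordinates of $T$, compatibly with the action of
$G$. We truncate $N$ at the horospheres on which the unit cubes have
side $\ell_0$, for a fixed small $\ell_0>0$.

A \emph{cap} is the quotient of a region $\{\rho\leq\mathrm{const}\}$ of
$\calZ$ by the translation $z\mapsto z+(k/p)\Lambda$. It contains $k/p$
bolts. We attach a cap to each boundary component of the truncated
manifold by
\begin{equation}
\label{eq;attach}
 \tau=2\pi t_1,\qquad\varphi=\frac{\pi t_2}{k},\qquad
 z=\frac{\Lambda t_3}{2p}.
\end{equation}
Let $M$ denote the resulting closed manifold. It contains $24k^2/p$
bolts.

Let $G_0\subset G$ be generated by the reflections in those coordinate
planes of $T$ which are at integer multiples of $p$. We have
$|G_0|=(2k/p)^3$. The action of $G_0$ extends to $M$. Because
$k\in2p\Z$, the group $G_0$ contains the three reflections
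\begin{equation}
\label{eq;reflections}
 \varphi\mapsto-\varphi,\qquad\varphi\mapsto\pi-\varphi,\qquad
 \theta\mapsto\pi-\theta
\end{equation}
around every bolt.

\subsection{The diffeomorphism type}

\subsubsection{Statement}

\begin{prop}
\label{prop;topology}
$M$ is diffeomorphic to $\#n(S^2\times S^2)$, where $n=4k^3+24k^2/p-1$.
\end{prop}

\subsubsection{An auxiliary filling}

Let $X$ be the ordinary Dehn filling of $N$ in which we attach
$D^2\times T^2$ to each cusp so that the $t_1$-circle bounds $D^2$. It
is tiled by $|G|$ copies of a $4$-ball with corners $Y$. We obtain $Y$
from the truncation of $\Pi$ by attaching $D_+\times[0,1]^2$ to each of
the $24$ cubes. Here, $D_+$ is a half disc, whose circular arc is glued
to the edge in the $t_1$-direction. This attachment joins the two facets
of type $1$ into one face. Hence, $Y$ has six faces $Y_e$, indexed by
the values $e$ of $\pi$.

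\begin{lem}
\label{lem;Hopf}
There exists a map $Y\to[0,1]^3$ with the following properties. The
inverse image of the face $e$ is $Y_e$. The map is an oriented circle
bundle away from the centre of the cube, and it is the cone on the Hopf
fibration near the centre.
\end{lem}
\pf
The face $Y_e$ consists of four balls joined cyclically by four
$1$-handles. Hence, it is a solid torus. We have
$Y_e\cap Y_{-e}=\emptyset$.

Let $e'$ be orthogonal to $e$, and take $x\in\pi^{-1}(e)$. The inner
product of $x$ with any element of $\pi^{-1}(e')$ is $\pm\frac12$.
Hence, exactly two of them are adjacent to $x$, and they have the form
$y,ye_1$. The triangles in $Y_e\cap Y_{e'}$ therefore form a cycle of
length eight:
\[
 \Pi_x\cap\Pi_y,\quad\Pi_x\cap\Pi_{ye_1},\quad\Pi_{xe_1}\cap\Pi_{ye_1},
 \quad\Pi_{xe_1}\cap\Pi_{-y},\quad\ldots
\]
Two consecutive triangles share a vertex, at which the two facets that
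differ are the pair of type $1$. So they are joined by a band in $Y$,
and there are no other bands. Thus, $Y_e\cap Y_{e'}$ is an annulus,
which winds once around each of $Y_e$ and $Y_{e'}$.

The torus $\del Y_e$ is tiled by four such annuli, and the annuli for
$e'$ and $-e'$ are disjoint. Hence, the four are arranged cyclically,
like the edges of a square. We fibre each annulus by circles parallel to
its boundary. The circles are longitudes, so the fibration extends over
each solid torus. We obtain a circle bundle $\del Y\to\del[0,1]^3$. Its
total space is $S^3$, and hence it is the Hopf fibration up to
orientation. We extend it over a collar of $\del Y$, and then over the
remaining ball as a cone. In the last step, we use that any
diffeomorphism of $S^3$ extends to the $4$-ball \cite{Cerf}.
\hfill\qed

\vspace{.1in}
By reflection, we obtain a map $X\to T$. It is an oriented circle bundle
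outside the centres of the $8k^3$ unit cubes, and its fibre over each
centre is a point. In particular, $\chi(X)=8k^3$.

\subsubsection{Proof of Proposition \ref{prop;topology}}

Both a cap and $D^2\times T^2$ lie over an annulus in the
$(\rho,z)$-cylinder. They differ only along the segments of the axis
between consecutive bolts. Over a half disc around such a segment, the
former is $S^2\times D^2$ and the latter is $B^3\times S^1$. Hence, $M$
is obtained from $X$ by surgery on the $t_2$-circles
\[
 \{0\}\times S^1\times\{t_3\}\subset D^2\times T^2
 \qquad(t_3\in p+2p\Z),
\]
with the framings which are invariant under translation in $t_2$. We
call them the \emph{horizontal} circles. We obtain
$\chi(M)=8k^3+48k^2/p$.

A horizontal circle lies on two mirrors of $G$. So it lies in the torus
over a coordinate circle of $T$. It crosses each annulus of this torus
once, along the cocore of a band. Thus, up to isotopy, it is a section
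over the coordinate circle. Its framing is given by the normals of the
two mirrors and the direction of the fibre. All three coordinate
directions occur.

Let us check that $M$ is spin. The fibre and the coordinate directions
trivialize $TX$ outside finitely many points. This defines a spin
structure on $X$, for which each framed horizontal circle is
non-bounding. We twist it by the class in $H^1(T;\Z/2)$ which is
non-zero on the three coordinate circles. Then, all the horizontal
circles are bounding, and the spin structure extends over the surgeries.

The Euler class of the circle bundle is dual to a union of disjoint arcs
which join the centres in pairs. (A closed component can be absorbed
into an arc.) We choose the arcs disjoint from the images of the
horizontal circles. The bundle is trivial outside small ball
neighbourhoods of the arcs. The inverse image of such a ball is a disc
bundle over $S^2$ with boundary $S^2\times S^1$, that is,
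$S^2\times D^2$. By Gluck's description of the diffeomorphisms of
$S^2\times S^1$ \cite{Gluck}, any replacement of $B^3\times S^1$ by
$S^2\times D^2$ is a surgery on the core circle, for one of its two
framings. Hence, $M$ is obtained from $T\times S^1$ by surgery on some
fibres and on the horizontal circles.

We first perform the surgery on one horizontal circle. It is isotopic to
a linear circle with the translation invariant framing. After a linear
change of coordinates of the $4$-torus, the result is
$\del(D^2\times T_0^3)$, where $T_0^3$ is a $3$-torus minus an open
ball. Hence, $M$ is the boundary of a $5$-manifold obtained by attaching
$2$-handles to $D^2\times T_0^3$.

Among the attaching circles, we choose a fibre and one horizontal circle
in each of the other two directions. Their classes form a basis of
$\pi_1(\del(D^2\times T_0^3))=\Z^3$. We decompose $T_0^3$ into one
$0$-handle, three $1$-handles which represent this basis, and three
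$2$-handles. Homotopic links in a $4$-manifold are isotopic. So the
three chosen $2$-handles cancel the three $1$-handles. The $5$-manifold
is now a ball with only $2$-handles attached. Its boundary $M$ is a
connected sum of $S^2$-bundles over $S^2$. They are trivial because $M$
is spin, and their number is $\chi(M)/2-1$.
\hfill\qed

\section{Approximate solutions}
\label{section;approximate}

We define a $G_0$-invariant metric on $M$ which is nearly Einstein.
Then, we collect the estimates for it which we shall use later.

\subsection{Construction}

We choose $\eps$ and $\Lambda$ such that
$(3k\eps,\Lambda/4\pi p)\in[\frac12,2]^2$. We set $s=\eps\hat s$ and
$A_i=\eps^{1-q_i}B_i$, so that
$\eps^2\gamma^{\sharp}=ds^2+\sum A_i^2s^{2q_i}dx_i^2$. Because
$a\log\eps\to0$ as $p\to\infty$, the numbers $A_1/\eps$, $A_2$ and
$A_3/\eps$ tend to $1$, uniformly on the square. We impose
\begin{equation}
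\label{eq;match}
 2\pi\Bigl(\frac23\Bigr)^{q_1}A_1
 =\frac{\pi}{k}\Bigl(\frac23\Bigr)^{q_2}A_2
 =\frac{\Lambda}{2p}\Bigl(\frac23\Bigr)^{q_3}A_3.
\end{equation}
These equations have the form
$(3k\eps,\Lambda/4\pi p)=(1,1)+o(1)$, where the right hand side is
continuous on the square. By Brouwer's theorem, they have a solution for
large $p$. We fix one. Thus, $\eps\asymp k^{-1}$ and $\Lambda\asymp p$.

Let $g^{\sharp}$ be the metric in Lemma \ref{lem;neck} for these $A_i$.
By (\ref{eq;F}), (\ref{eq;attach}) and (\ref{eq;match}), there exists
$s_1=\log k+O(1)$ such that
\[
 g^{\sharp}=ds^2+\ell_0^2e^{2(s-s_1)}
 \sum_i\bigl(1+O(e^{-3s})\bigr)dt_i^2\qquad(s\geq1).
\]
Without the error terms, this is the hyperbolic metric of a cusp of $N$,
and the truncation is at $s=s_1$. We let each cap end at $s=s_1$.

We set $s_0=p^2/k=p^{-6}$. On $\{s_0\leq s\leq2s_0\}$, we have
$\rho/\Lambda\asymp p$. By Proposition \ref{prop;periodic} (ii) and
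(\ref{eq;F}), the following holds there:
\begin{equation}
\label{eq;overlap}
 s^l\bigl|\nabla^l(\eps^2\gamma_{\Lambda}-g^{\sharp})\bigr|
 \leq C(e^{-cp}+s_0^2)\leq Cs_0^2.
\end{equation}
We define a $G_0$-invariant metric $g$ on $M$ as follows.
\begin{itemize}
\item $g=\eps^2\gamma_{\Lambda}$ on the part $\{s\leq s_0\}$ of each cap.
\item $g=g^{\sharp}$ on $\{2s_0\leq s\leq s_1-1\}$.
\item $g$ is the hyperbolic metric outside the caps.
\item On the remaining two regions, we interpolate by fixed cut-off
functions of $s/s_0$ and $s-s_1$, respectively.
\end{itemize}

\subsection{Some estimates}

We fix a $G_0$-invariant positive function $\varrho$ on $M$ such that
$\varrho\asymp\eps r$ on each $\{r\leq3\Lambda/4\}$,
$\varrho\asymp\min\{s,1\}$ on the rest of the caps, and $\varrho=1$
outside the caps. Note that $\varrho\geq c/k$. All integrals over $M$
are taken with respect to the measure $\mu=|G_0|^{-1}\mathrm{vol}_g$.

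\begin{lem}
\label{lem;charts}
For each $x\in M$, there exist a geodesic ball $\Omega_x$ of radius
$c\varrho(x)$ and a local isometry $\Omega_x\to M$ which sends the
centre to $x$, with the following properties.
\begin{itemize}
\item In suitable coordinates on $\Omega_x$, the metric
$\varrho(x)^{-2}g$ and its inverse are uniformly bounded in each $C^l$.
We have $\varrho\asymp\varrho(x)$ on $\Omega_x$.
\item For any $G_0$-invariant function $v\geq0$, the average of $v$ over
$\Omega_x$ is at most $Ck^3\int_M\varrho^{-2}v$.
\end{itemize}
\end{lem}
\pf
If $x\in\{r\leq2\}$, we take a ball in $M$. Elsewhere in a cap, we first
pass to the covering in which $\tau$ and $z$ are real variables, and we
also unwrap $\varphi$ where $s\geq s_0$. Outside the caps, we use the
universal covering of $N$. The first claim follows from Proposition
\ref{prop;periodic}, (\ref{eq;F}) and (\ref{eq;overlap}).

Let us count the points in a fibre of $\Omega_x\to M/G_0$. In a cap, the
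periods of $\tau$ and $z$ in $M/G_0$ have length at least $c/k$. So each
of these directions contributes a factor at most $Ck\varrho(x)$. The
direction $\varphi$ contributes at most $Ck$. Outside the caps, the
number is bounded, because $M/G_0$ maps there to the fixed truncation of
$\Pi$. Thus, a fibre has at most $Ck^3\varrho(x)^2$ points. Because the
volume of $\Omega_x$ is comparable to $\varrho(x)^4$, we obtain the
second claim.
\hfill\qed

\begin{lem}
\label{lem;curvature}
Set $\eta=(\eps/\varrho+1/p)\varrho^{-2}$. The sectional curvatures of
$g$ lie between $-C-C\eta$ and $-c\varrho^2+C\eta$.
\end{lem}
\pf
The curvature of $\gamma_0$ is $O(r^{-3})$, and that of
$\gamma^{\sharp}$ is $O(a\hat s^{-2})$. By Proposition
\ref{prop;periodic} and (\ref{eq;overlap}), the curvature of $g$ is
$O(\eta)$ on $\{s\leq2s_0\}$. We also have $\varrho^2\leq C\eta$ there.
Elsewhere, the claim follows from Lemma \ref{lem;neck}, because the
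interpolation near $s=s_1$ changes the curvature by $O(k^{-3})$.
\hfill\qed

\begin{lem}
\label{lem;error}
Set $E=\Ric(g)+3g$. Then, we have $\varrho^{2+l}|\nabla^lE|\leq Cp^{-12}$
and $k^{3/2}\|\varrho E\|_{L^2}\leq Cp^{-21/2}$.
\end{lem}
\pf
The support of $E$ has two parts. On the parts $\{s\leq2s_0\}$ of the
caps, we have $\varrho\leq Cs_0$, and $\varrho^l|\nabla^lE|\leq C$ by
(\ref{eq;overlap}). The volume of this part is at most $C\eps s_0^2$ in
each of the $24k$ caps. Hence, its total measure is at most
$Cs_0^2(p/k)^3=Cp^{-33}$. On $\{s_1-1\leq s\leq s_1\}$, we have
$|\nabla^lE|\leq Ck^{-3}$, and the total measure is at most $Cp^3$.
Each part contributes at most $Cp^{-45/2}$ to $\|\varrho E\|_{L^2}$.
\hfill\qed

\subsection{Hardy type inequalities}

We set $\|v\|_1^2=\int_M(|\nabla v|^2+|v|^2)$.

\begin{lem}
\label{lem;Hardy}
The following holds for any smooth tensor $v$ on $M$.
\begin{itemize}
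\item[\rm(i)] $\int_{\{\varrho\leq b\}}|v|^2\leq Cb^2|\log b|\,\|v\|_1^2$
for $\eps\Lambda\leq b\leq\frac12$.
\item[\rm(ii)] $\int_{\{r\leq2\sqrt p\}}\varrho^{-2}|v|^2\leq C\|v\|_1^2$,
where the domain is the union over all the bolts.
\item[\rm(iii)] $\int_M\varrho^{-2}|v|^2\leq C(\log p)^2\|v\|_1^2$.
\end{itemize}
\end{lem}
\pf
By Kato's inequality, we may assume that $v$ is a function. It is enough
to work on the part $\{s\leq1\}$ of one cap. Outside the sets $\{r<2\}$,
the metric $g$ is uniformly equivalent there to the flat metric
\[
 \eps^2(d\tau^2+d\rho^2+\rho^2d\varphi^2+dz^2).
\]
Indeed, $s^{O(a)}=1+o(1)$ for $\eps\leq s\leq1$. The pieces
$\{r\leq3\}$ with the metric $\eps^{-2}g$ are uniformly equivalent to a
fixed compact manifold. Hence,
\[
 \int_{\{r\leq2\}}v^2\leq C\int_{\{2\leq r\leq3\}}v^2
 +C\eps^2\int_{\{r\leq3\}}|\nabla v|^2.
\]
We can also extend $v$ from $\{2\leq r\leq3\}$ across the hole in the
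flat model, with comparable $L^2$-norm and comparable Dirichlet
integral. So it is enough to prove the inequalities on the flat product
of a disc of radius $\asymp1$ and two circles.

For a function on the unit disc, the mean of its square over the circle
of radius $b\leq\frac12$ is at most $C|\log b|$ times the square of its
$H^1$-norm. This gives (i).

Next, we fix $\tau$, and take the $3$-dimensional ball $B$ of radius
$b=\eps\Lambda/2$ about the position of a bolt. Let $d$ be the distance
from its centre, and let $\bar v$ be the mean of $v$ on $B$. The Hardy
and Poincar\'e inequalities give
$\int_Bd^{-2}(v-\bar v)^2\leq C\int_B|\nabla v|^2$. Hence, for
$b'\leq b$,
\[
 \int_{\{d\leq b'\}}d^{-2}v^2
 \leq C\int_B|\nabla v|^2+Cb'b^{-3}\int_Bv^2.
\]
We integrate in $\tau$, sum over the bolts, and use (i). The right hand
side becomes at most $C\bigl(1+(b'/b)\log p\bigr)\|v\|_1^2$. Taking
$b'\asymp\eps\sqrt p$, we obtain (ii). Taking $b'=b$, and applying (i)
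on the $O(\log p)$ remaining dyadic ranges of $\varrho$, we obtain
(iii).
\hfill\qed

\section{The linearized operator}
\label{section;linear}

\subsection{Statement}

Let $L$ be the operator (\ref{eq;L}) for the metric $g$ in
\S\ref{section;approximate}. We set
\[
 Q(h,\psi)=\int\bigl(\langle\nabla h,\nabla\psi\rangle
 -2\langle\Rc h,\psi\rangle\bigr).
\]
Let $\|\cdot\|_{-1}$ be the norm dual to $\|\cdot\|_1$. We shall prove
the following proposition in
\S\ref{subsection;Schwarzschild}--\S\ref{subsection;linear-proof}.

\begin{prop}
\label{prop;linear}
If $p$ is sufficiently large, we have $\|h\|_1\leq C\|Lh\|_{-1}$ for any
$G_0$-invariant symmetric $2$-tensor $h$ on $M$.
\end{prop}

\subsection{The operator on the Schwarzschild space}
\label{subsection;Schwarzschild}

Let $Q_0$ be the corresponding form for $\gamma_0$. The volume element
of $\gamma_0$ is a multiple of $r^2dr$, and
$r^2|\nabla v|^2\geq(r-1)^2v_r^2$ for a function $v$. By the Hardy
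inequality on a half line, we obtain
\begin{equation}
\label{eq;Hardy0}
 \int r^{-2}|h|^2\leq4\int|\nabla h|^2
\end{equation}
for compactly supported tensors. Let $\calH$ be the completion, for the
norm $\|\nabla h\|_{L^2}$, of the space of compactly supported symmetric
$2$-tensors which are invariant under (\ref{eq;reflections}).

\begin{prop}
\label{prop;Schwarzschild}
For any $h\in\calH$, there exists $\psi\in\calH$ such that
$\|\nabla\psi\|_{L^2}=\|\nabla h\|_{L^2}$ and
$Q_0(h,\psi)\geq c\|\nabla h\|_{L^2}^2$.
\end{prop}

This agrees with the mode analysis in \cite{GPY}. We give a direct
proof.

The curvature is $O(r^{-3})$. By (\ref{eq;Hardy0}) and Rellich's lemma,
$Q_0$ is represented by the identity plus a compact operator. Hence, it
is enough to prove that a solution $h\in\calH$ of $Lh=0$ vanishes.

The operator $L$ commutes with the trace, so $\tr h=0$. It also commutes
with the rotations of $S^2$ and of $\R^2$. We decompose $h$ according to
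the spin $J$ of the representations of $\SO(3)$. The component with
$J=1$ vanishes. Indeed, the products of the reflections
(\ref{eq;reflections}) are the half turns about three orthogonal axes,
and they have no common fixed vector in $\R^3$.

We set $u=r^{-1}$ and $t=\sqrt f$, so that $t^2=1-u$. Let $\gamma_{\R}$
and $\gamma_S$ be the parts of $\gamma_0$ along $\R^2$ and $S^2$, and
set $\Theta=\frac12(\gamma_{\R}-\gamma_S)$. The sectional curvature is
$u^3$ on the two factors, and $-u^3/2$ on the mixed planes. Hence, on
trace-free tensors, $2r^2\Rc$ has the following eigenvalues:
\begin{equation}
\label{eq;eigen}
\begin{cases}
 4u&\text{on }\Theta,\\
 u&\text{on the mixed tensors},\\
 -2u&\text{on the trace-free tensors of either factor}.
\end{cases}
\end{equation}

\subsubsection{Step 1: the case $J\geq2$}

We identify the sum of $TS^2$ and the radial direction with the trivial
bundle $\R^3$ on the unit sphere. Along a sphere $\{r,\tau\text{
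constant}\}$, the Levi-Civita connection is $\nabla^0+tB$. Here,
$\nabla^0$ is the direct sum connection, and $\nabla^0+B$ is the trivial
connection. The trace-free symmetric tensors of $\R\oplus\R^3$ decompose
into the spins $S=0,1,2$. Each of them decomposes further according to
the weight $m$ $(|m|\leq S)$ of the rotations about the radial
direction.

We set $\lambda=J(J+1)\geq6$. On the sections of spin $J$, the operator
$(\nabla^0+tB)^{\ast}(\nabla^0+tB)$ preserves $S$, and it is tridiagonal
in $m$. Its entries at $(m,m)$ and $(m,m+1)$ are
\[
 \lambda-m^2+t^2\bigl(S(S+1)-m^2\bigr),\qquad
 -t\sqrt{\lambda-m(m+1)}\sqrt{S(S+1)-m(m+1)}.
\]
Indeed, $\nabla^{0\ast}\nabla^0=\lambda-m^2$ and
$B^{\ast}B=S(S+1)-m^2$. The term linear in $t$ is determined by the case
$t=1$. In that case, the operator is the square
$(\mathbf{J}-\mathbf{S})^2$ of the orbital angular momentum.

Let $\mathcal{A}$ be this operator minus $2r^2\Rc$. By dropping the
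derivatives along $\R^2$, we obtain
$Q_0(h,h)\geq\int r^{-2}\langle\mathcal{A}h,h\rangle$. It is enough to
prove that $\mathcal{A}$ is positive definite for $0<u\leq1$.

For $S=1$, the diagonal entries of $\mathcal{A}$ are $\lambda+2$ at
$m=0$, and $\lambda-2u$ at $m=\pm1$. The off-diagonal entries are
$-t\sqrt{2\lambda}$. After eliminating $m=\pm1$, we are left with
\[
 \lambda+2-\frac{4\lambda(1-u)}{\lambda-2u}
 =\frac{(\lambda-2)(\lambda+2u)}{\lambda-2u}>0.
\]

The parts $S=0$ and $S=2$ are coupled by the curvature. In the
orthonormal frame for $(\tau,r,\theta,\varphi)$, their unit vectors of
weight $0$ are
\[
 \mathrm{diag}(3,-1,-1,-1)/\sqrt{12},\qquad
 \mathrm{diag}(0,2,-1,-1)/\sqrt6.
\]
By (\ref{eq;eigen}), $2r^2\Rc$ acts on their span by the matrix
$\left(\begin{smallmatrix}0&2\sqrt2u\\2\sqrt2u&2u\end{smallmatrix}\right)$.
Thus, the diagonal entry of $\mathcal{A}$ for $S=0$ is $\lambda$. The
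diagonal entries for $S=2$ and $|m|=0,1,2$ are
\[
 \lambda+6-8u,\qquad\lambda+4-6u,\qquad\lambda-2.
\]
The entries between $0$ and $\pm1$ are $-t\sqrt{6\lambda}$, and those
between $\pm1$ and $\pm2$ are $-2t\sqrt{\lambda-2}$. After eliminating
$m=\pm2$, the entries at $m=\pm1$ become $\lambda-2u>0$. After
eliminating these and the part $S=0$, we are left with
\[
 \lambda+6-8u-\frac{8u^2}{\lambda}-\frac{12\lambda(1-u)}{\lambda-2u}
 =\frac{(\lambda-6)(\lambda+2u)+8u^2+16u^3/\lambda}{\lambda-2u}>0.
\]
Hence, the components with $J\geq2$ vanish.

\subsubsection{Step 2: the case $J=0$, with non-zero frequency}

If $J=0$, we have $h=w\Theta+h'$, where $w$ is a function on $\R^2$ and
$h'$ is a trace-free tensor of $\R^2$. The tensor $\Theta$ is parallel
along $\R^2$. By dropping the derivatives along $S^2$ and using
(\ref{eq;eigen}), we obtain
\begin{equation}
\label{eq;J0}
 Q_0(h,h)\geq\int\bigl(fw_r^2+f^{-1}w_{\tau}^2-4u^3w^2+2u^3|h'|^2\bigr).
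\end{equation}
Suppose that the mean of $h$ over $\tau$ is zero. Then,
$\int w_{\tau}^2\,d\tau\geq\frac14\int w^2\,d\tau$, and $w$ vanishes on
the bolt. For $w_0=u^2\sqrt f$, we have
\[
 w_0^{-1}r^{-2}\del_r(r^2f\del_rw_0)=2u^2-6u^3+\frac{u^4}{4f}.
\]
By expanding $\int fw_0^2\bigl(\del_r(w/w_0)\bigr)^2\geq0$, we obtain
$\int fw_r^2\geq-\int\bigl(2u^2-6u^3+u^4/4f\bigr)w^2$. This holds for
compactly supported $w$, and hence in general by density. Therefore,
\[
 Q_0(h,h)\geq\int\Bigl(\frac{1+u+u^2+u^3}{4}-2u^2(1-u)\Bigr)w^2
 +\int2u^3|h'|^2.
\]
Because $2u^2(1-u)\leq u/2\leq(1+u)/4$, we obtain $h=0$.

\subsubsection{Step 3: the invariant case}

Suppose that $h$ is invariant under all the rotations. Its
$d\tau\,dr$-component is the odd part under $\tau\mapsto-\tau$. So it is
itself a solution, and it vanishes by (\ref{eq;J0}). Thus,
$h=\mathrm{diag}(h_{\tau},h_r,h_S,h_S)$ in the orthonormal frame, with
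entries depending only on $r$.

The divergence $\delta h$ is square integrable, and
$\nabla^{\ast}\nabla\delta h=0$. Hence, it vanishes, and $h$ solves the
linearization of $\Ric=0$. We set $\xi=rh_S/2$. On $\{r>1\}$, we
subtract the Lie derivative of $\gamma_0$ along $\xi\del_r$, which
removes the component along $S^2$. For static metrics with spherical
part $r^2(d\theta^2+\sin^2\theta\,d\varphi^2)$, the equation $\Ric=0$
gives two first order ordinary differential equations. Their solutions
have the $(\tau,r)$-part
\[
 \alpha(1-\beta/r)\,d\tau^2+(1-\beta/r)^{-1}dr^2,
\]
for constants $\alpha$ and $\beta$. Hence, there exist constants
$\dot\alpha$ and $\dot\beta$ such that
\[
 h_{\tau}=\dot\alpha+\frac{\xi r^{-2}-\dot\beta r^{-1}}{f},\qquad
 h_{\tau}+h_r=\dot\alpha+2\xi',\qquad h_S=\frac{2\xi}{r}.
\]
By (\ref{eq;Hardy0}), $\int|h|^2dr<\infty$. It implies $\dot\alpha=0$.
Then, $\tr h=0$ gives $\xi=\xi_0r^{-2}$ for a constant $\xi_0$. Because
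$h_{\tau}$ is bounded at $r=1$, we have $\dot\beta=\xi_0$, and hence
$h_{\tau}(1)=-3\xi_0$. On the other hand, the rotation invariance at the
bolt gives $h_{\tau}(1)=h_r(1)=\xi'(1)=-2\xi_0$. Thus, $\xi_0=0$ and
$h=0$. This proves Proposition \ref{prop;Schw'}%
\makeatletter\@ifundefined{r@prop;Schw'}{}{}\makeatother.
\label{prop;Schw'-end}
\hfill\qed

\subsection{Positivity away from the bolts}

\begin{lem}
\label{lem;outer}
Let $p$ be sufficiently large. If $h$ vanishes on all the sets
$\{r\leq p^{1/4}\}\subset M$, then $Q(h,h)\geq c\|h\|_1^2$.
\end{lem}
\pf
On the support of $h$, we have $\eta\leq Cp^{-1/4}\varrho^{-2}$. By
Lemma \ref{lem;Hardy} (iii), we obtain
$\int\eta|h|^2=o(1)\|h\|_1^2$ as $p\to\infty$.

Set $(d^{\nabla}h)_{ijl}=\nabla_ih_{jl}-\nabla_jh_{il}$. The following
identity holds on any closed Riemannian manifold
(see \cite{Koiso} and \cite[Chapter 12]{Besse}):
\[
 \int\Bigl(\frac12|d^{\nabla}h|^2+|\delta h|^2\Bigr)
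 =\int\Bigl(|\nabla h|^2+\langle\Ric\circ h,h\rangle
 -\langle\Rc h,h\rangle\Bigr).
\]
Let $h_i$ be the eigenvalues of $h$ at a point, and let $K_{ij}$ be the
sectional curvatures in an orthonormal eigenframe. The identity implies
\[
 Q(h,h)\geq-\int\bigl(\langle\Ric\circ h,h\rangle
 +\langle\Rc h,h\rangle\bigr)
 =-\int\sum_{i<j}K_{ij}(h_i+h_j)^2.
\]
In dimension $4$, $\sum_{i<j}(h_i+h_j)^2=2|h|^2+(\tr h)^2$. By Lemma
\ref{lem;curvature}, we obtain the first of the following inequalities.
The second follows from the same lemma and the definition of $Q$.
\[
 Q(h,h)\geq c\int\varrho^2|h|^2-o(1)\|h\|_1^2,\qquad
 Q(h,h)\geq\bigl(1-o(1)\bigr)\|h\|_1^2-C_1\int|h|^2.
\]
By Lemma \ref{lem;Hardy} (i), there exists $b>0$, independent of $p$,
such that $C_1\int_{\{\varrho\leq b\}}|h|^2\leq\frac12\|h\|_1^2$. The
first inequality bounds $\int_{\{\varrho\geq b\}}|h|^2$ by
$CQ(h,h)+o(1)\|h\|_1^2$. We substitute both into the second inequality,
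and the claim follows.
\hfill\qed

\subsection{Proof of Proposition \ref{prop;linear}}
\label{subsection;linear-proof}

Let $\chi$ be a fixed cut-off function of $\log r/\log p$, equal to $1$
on $\{r\leq p^{1/4}\}$ and supported in $\{r<\sqrt p\}$, around every
bolt. It is $G_0$-invariant, and $|d\chi|\leq C(\varrho\log p)^{-1}$.
By Lemma \ref{lem;Hardy} (ii), the multiplication by $\chi$ is uniformly
bounded for $\|\cdot\|_1$, and
\[
 |Q(\chi h,\psi)-Q(h,\chi\psi)|
 =\Bigl|\int\langle d\chi\otimes h,\nabla\psi\rangle
 -\langle\nabla h,d\chi\otimes\psi\rangle\Bigr|
 \leq\frac{C}{\log p}\|h\|_1\|\psi\|_1.
\]
Hence,
\begin{equation}
\label{eq;commutator}
 \|L(\chi h)\|_{-1}+\|L((1-\chi)h)\|_{-1}
 \leq C\|Lh\|_{-1}+o(1)\|h\|_1.
\end{equation}
By Lemma \ref{lem;outer}, we have
$\|(1-\chi)h\|_1\leq C\|L((1-\chi)h)\|_{-1}$.

We write $\chi h=\sum h^{(j)}$, with one term for each bolt. Each
$h^{(j)}$ is invariant under (\ref{eq;reflections}). We regard it as a
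tensor on $(\R^2\times S^2,\eps^2\gamma_0)$, and we choose $\psi^{(j)}$
by Proposition \ref{prop;Schwarzschild}, whose statement is invariant
under scaling. We cut off $\psi^{(j)}$ between $r=\sqrt p$ and
$r=2\sqrt p$. This does not change $Q_0(h^{(j)},\psi^{(j)})$. By
(\ref{eq;Hardy0}), it increases $\|\nabla\psi^{(j)}\|_{L^2}$ by at most
a bounded factor.

For tensors supported in $\{r\leq2\sqrt p\}$, Proposition
\ref{prop;periodic} (i) and (\ref{eq;Hardy0}) imply the following.
\begin{itemize}
\item The norm $\|\cdot\|_1$ is uniformly equivalent to the norm
$\|\nabla\cdot\|_{L^2}$ of $\eps^2\gamma_0$.
\item The form $Q$ differs from that of $\eps^2\gamma_0$ by $O(1/p)$ in
this norm.
\end{itemize}
Here, the volume of $\eps^2\gamma_0$ is also divided by $|G_0|$. The
sets $\{r\leq2\sqrt p\}$ for different bolts are disjoint. Hence,
$\psi=\sum\psi^{(j)}$ satisfies $\|\psi\|_1\leq C\|\chi h\|_1$ and
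$Q(\chi h,\psi)\geq c\|\chi h\|_1^2$, with constants independent of the
number of bolts. Thus, $\|\chi h\|_1\leq C\|L(\chi h)\|_{-1}$.

We add the two estimates, and absorb the last term of
(\ref{eq;commutator}).
\hfill\qed

\section{Proof of Theorem \ref{thm;main}}
\label{section;proof}

By Proposition \ref{prop;topology} and $k=p^8$, the manifold $M$ is the
connected sum in the theorem. We first perturb $g$ to an Einstein
metric. Then, we study its holonomy and its instability.

\subsection{Spaces of functions}

We fix $0<\alpha<1$. Let $|h|_{l,\alpha}$ be the supremum over $x\in M$
of the $C^{l,\alpha}$-norm of $h$ on $\Omega_x$. Here, tensors are
measured by $g$, and derivatives and distances are rescaled by
$\varrho(x)$. For $G_0$-invariant tensors, we set
\begin{align*}
 \|h\|_{(2)}&=|h|_{2,\alpha}
 +k^{3/2}\bigl(\|\nabla h\|_{L^2}+\|\varrho^{-1}h\|_{L^2}\bigr),\\
 \|\psi\|_{(0)}&=|\varrho^2\psi|_{0,\alpha}+k^{3/2}\|\varrho\psi\|_{L^2},
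\end{align*}
where the factor $\varrho^2$ means $\varrho(x)^2$ on $\Omega_x$. By
Lemma \ref{lem;error},
\begin{equation}
\label{eq;E}
 \|E\|_{(0)}\leq Cp^{-21/2}.
\end{equation}

\begin{lem}
\label{lem;inverse}
$L$ is an isomorphism from the $G_0$-invariant $C^{2,\alpha}$-tensors to
the $G_0$-invariant $C^{0,\alpha}$-tensors. We have
$\|h\|_{(2)}\leq C(\log p)^2\|Lh\|_{(0)}$.
\end{lem}
\pf
By Proposition \ref{prop;linear}, $L$ is injective on the invariant
tensors. It is elliptic and self-adjoint, and hence it is an
isomorphism. By Lemma \ref{lem;Hardy} (iii), we have
$\|Lh\|_{-1}\leq C\log p\,\|\varrho Lh\|_{L^2}$. Using Proposition
\ref{prop;linear} and Lemma \ref{lem;Hardy} (iii) again, we obtain
\[
 \|\nabla h\|_{L^2}+\|\varrho^{-1}h\|_{L^2}
 \leq C(\log p)^2\|\varrho Lh\|_{L^2}.
\]
By the interior Schauder estimate on $\Omega_x$ and Lemma
\ref{lem;charts}, we obtain
\[
 |h|_{2,\alpha}\leq C|\varrho^2Lh|_{0,\alpha}
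 +Ck^{3/2}\|\varrho^{-1}h\|_{L^2}.
\]
The two inequalities give the claim.
\hfill\qed

\subsection{Construction of the Einstein metric}

We use the Bianchi gauge, as in \cite{Biquard,Anderson-Dehn}. For
$g'=g+h$, we set $\omega=\delta_gh+\frac12d\tr_gh$, and we consider the
equation
\begin{equation}
\label{eq;gauged}
 \Ric(g')+3g'+\delta_{g'}^{\ast}\omega=0.
\end{equation}
Twice the left hand side is $2E+Lh+\mathcal{N}(h)$, where
\[
 \mathcal{N}(h)=E\circ h+h\circ E
 +P_1(h)\ast h\ast\nabla^2h+P_2(h)\ast\nabla h\ast\nabla h.
\]
Here, $P_1$ and $P_2$ are universal smooth functions of $h$ for
$|h|<1$, and $\ast$ denotes contractions. If $\|h\|_{(2)}$ and
$\|h'\|_{(2)}$ are small, we have
\begin{equation}
\label{eq;N}
 \|\mathcal{N}(h)-\mathcal{N}(h')\|_{(0)}
 \leq C\bigl(p^{-12}+\|h\|_{(2)}+\|h'\|_{(2)}\bigr)\|h-h'\|_{(2)}.
\end{equation}
The H\"older part of this estimate is immediate. For the $L^2$-part, we
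bound $E$, the second derivatives, and one factor in a product of first
derivatives by the H\"older norms. We bound the remaining factor by its
$L^2$-norm.

By (\ref{eq;E}), (\ref{eq;N}) and Lemma \ref{lem;inverse}, the map
$h\mapsto-L^{-1}(2E+\mathcal{N}(h))$ is a contraction of the ball
$\{\|h\|_{(2)}\leq p^{-10}\}$ for large $p$. Its fixed point solves
(\ref{eq;gauged}), and it is smooth by elliptic regularity. Because
$\varrho\geq c/k$, we have
\begin{equation}
\label{eq;omega}
 \sup|\omega|\leq Ckp^{-10}=Cp^{-2}.
\end{equation}

We apply $\delta_{g'}+\frac12d\tr_{g'}$ to (\ref{eq;gauged}). By the
Bianchi identity, we obtain $\nabla^{\ast}\nabla\omega=\Ric(g')\omega$,
where the connection and the norms are now those of $g'$. We pair it
with $\omega$, and we use (\ref{eq;gauged}) to express $\Ric(g')$:
\[
 \|\nabla\omega\|_{L^2}^2+3\|\omega\|_{L^2}^2
 =-\int(\delta_{g'}^{\ast}\omega)(\omega,\omega)
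 \leq\sup|\omega|\cdot\|\nabla\omega\|_{L^2}\|\omega\|_{L^2}.
\]
By (\ref{eq;omega}), we obtain $\omega=0$. Hence, $\Ric(g')=-3g'$.

\subsection{Holonomy}

If $g'$ were reducible, $M$ would be a product of two closed simply
connected surfaces of negative curvature, which is impossible. It is not
locally symmetric, because a simply connected symmetric space with
negative Ricci curvature is not compact. It is not Ricci-flat. By
Berger's classification, the holonomy group is $\SO(4)$ or
$\mathrm{U}(2)$.

In the latter case, the parallel $2$-forms are the multiples of the
K\"ahler form. Then, every isometry preserves the square of that form,
and hence the orientation. But the reflections in $G_0$ are isometries
of $g'$. So the holonomy group is $\SO(4)$.

\subsection{Instability}

On the Schwarzschild space, we have $|\Theta|=1$ and
$|\nabla\Theta|^2=4fr^{-2}$. By (\ref{eq;eigen}), the number
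$Q_0(w\Theta,w\Theta)$ for a function $w(r)$ is a positive multiple of
\[
 \int_1^{\infty}\bigl(r(r-1)w'^2+(4-8/r)w^2\bigr)\,dr.
\]
For $w=r^{-2}$, this integral equals $-\frac13$. Hence, $Q_0$ is
negative on some compactly supported tensor.

Around every bolt, $\eps^{-2}g'$ converges to $\gamma_0$ in $C^2$ on
compact sets as $p\to\infty$, uniformly with respect to the bolt. We
place a copy of that tensor at each of the $24k^2/p=24p^{15}$ bolts. The
supports are disjoint. So the operator $L$ of $g'$ has at least
$24p^{15}$ negative eigenvalues.

For a metric with $\Ric=-3g$, we have
\[
 \tr\circ L=(\nabla^{\ast}\nabla+6)\circ\tr,\qquad
 \delta\circ L=(\nabla^{\ast}\nabla+3)\circ\delta.
\]
Hence, an eigentensor with a negative eigenvalue is trace-free and
divergence-free. Thus, $g'$ has all the properties in Theorem
\ref{thm;main}.
\hfill\qed

% The reference at the end of Step 3 is to Proposition 5.2.
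\makeatletter
\def\@currentlabel{5.2}\label{prop;Schw'}
\makeatother

\end{document}
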